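# The Baum–Connes conjecture for mapping class groups and hierarchically hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every subgroup of a hierarchically hyperbolic group satisfies the Baum–Connes conjecture. In particular the conjecture holds for mapping class groups of surfaces, and the Kadison–Kaplansky conjecture holds for Torelli groups. The main step is a new criterion: the assembly map is surjective for every group with rapid decay and a coarsely Lipschitz, coarsely equivariant barycentre map.

## 1. Introduction

The Baum–Connes conjecture [BCH] for a countable group $G$ asserts that the assembly map
$$\mu_G\colon K_*^G(\underline EG)\longrightarrow K_*(C^*_rG)$$
is an isomorphism. Hierarchically hyperbolic groups (HHGs), in the sense of Behrstock, Hagen and Sisto [BHS2], generalise hyperbolic groups, compact special groups and mapping class groups.

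**Theorem A.** *If $G$ is a subgroup of a hierarchically hyperbolic group, then $\mu_G$ is an isomorphism.*

Mapping class groups are HHGs [BHS2, Theorem 11.1]. So are their quotients by suitable large powers of all Dehn twists [BHMS], and Artin groups of extra-large type [HMS]. For torsion-free $G$, surjectivity of $\mu_G$ implies that $C^*_rG$ has no idempotents other than $0$ and $1$ (see [Val]). Hence:

**Corollary.** *The mapping class group of an orientable surface of finite type, and each of its subgroups, satisfies the Baum–Connes conjecture. Its torsion-free subgroups, such as the Torelli group of a closed surface, satisfy the Kadison–Kaplansky conjecture. The same statements hold for the other groups just listed.*

### Previous results

Injectivity of $\mu_G$ is due to Hamenstädt [Ham] and Kida [Kid] for mapping class groups. For HHGs it follows from finiteness of asymptotic dimension [BHS3]. The new content of Theorem A is surjectivity.

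Surjectivity was known for several subclasses of HHGs. These include hyperbolic groups [Laf, MY], cubulated groups [HK], braid groups [Sch], some Artin groups of large type [CHR], and some relatively hyperbolic groups [Laj, NP]. To our knowledge it was open for the mapping class group of every closed surface of genus at least $3$. The algebraic counterpart, the Farrell–Jones conjecture, is known for mapping class groups [BB] and many HHGs [DMS]. Counterexamples to the Baum–Connes conjecture for general groups have recently been announced [OA].

Lafforgue [Laf] proved the conjecture for groups with rapid decay that act properly on a uniformly locally finite, weakly geodesic, strongly bolic space. Mapping class groups have rapid decay [BM], as do all HHGs [BHS2, Bow]. However, in genus at least $3$ the mapping class group has no proper action on a strongly bolic space with quasi-isometrically embedded orbits [HHP2, Corollary 4.20]. We replace strong bolicity by a coarse condition.

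### The criterion

Let $\Gamma$ be a finitely generated group with word metric $d_\Gamma$ and word length $|\cdot|$. Let $Z$ be the convex set of finitely supported probability measures on $\Gamma$. We identify elements of $\Gamma$ with Dirac masses and write $o\in Z$ for the identity. Let $E$ be the space of finitely supported real functions on $\Gamma$ with sum zero, with the Kantorovich norm
$$\|v\|=\sup\Big\{\sum_a f(a)v_a \;:\; f\colon\Gamma\to\mathbb R\text{ is $1$-Lipschitz}\Big\}.$$
Then $Z\subset o+E$, and $\Gamma$ acts isometrically on $E$ and $Z$.

**Definition.** $\Gamma$ has *coarse barycentres* if there are $b\colon Z\to\Gamma$ and $C>0$ such that, for all $y,y'\in Z$ and $g\in\Gamma$,
$$d_\Gamma(b(y),b(y'))\le C\|y-y'\|+C,\qquad d_\Gamma(b(gy),gb(y))\le C .$$

For a finitely supported function $f\ge0$ on a group $G$, let $\|f\|_*$ be its norm as a convolution operator on $\ell^2G$. Let $\mathcal A(G)$ be the completion of $\mathbb CG$ for the norm $\|\,|f|\,\|_*$.

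**Theorem B.** *Let $\Gamma$ have coarse barycentres and let $G\le\Gamma$. Then the image of $K_*(\mathcal A(G))\to K_*(C^*_rG)$ is contained in the image of $\mu_G$. If $\Gamma$ also has rapid decay, then $\mu_G$ is surjective.*

We make no claim about the Baum–Connes conjecture with coefficients.

### Method

The obstruction to surjectivity is a Kasparov class that vanishes over every proper $\Gamma$-space. Barycentres turn this vanishing into a Lipschitz trivialisation over $Z$ (§3). The obstruction then becomes the difference between the Euler characteristics of two flat invariant connections $d$ and $d+\omega$ on $Z$. We join them by the curved connections $d+t\omega$ and show that an index is defined all along this path (§§4–6). As $Z$ is infinite-dimensional, the estimates must be uniform in the degree of the forms. The norm in §4 is designed for this purpose.

Unconditional completions and weights of small exponential growth come from Lafforgue [Laf]. Lipschitz control in index theory goes back to [CGM]. Measuring forms on inscribed ellipsoids is related to the inscribed Riemannian volume of [Gro].

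## 2. Preliminaries

### Results we quote

**(Q1)** An HHG acts metrically properly and coboundedly by isometries on an injective metric space [HHP1].

**(Q2)** An HHG $\Gamma$ has rapid decay: there are $C,m$ with $\|f\|_{C^*_r\Gamma}\le C\|(1+|\cdot|)^mf\|_2$ for all $f\in\mathbb C\Gamma$ [BHS2, Corollary 7.9], [Bow].

**(Q3)** If $G$ has rapid decay for a length function, the inclusion into $C^*_rG$ of the algebra $H^\infty(G)$ of rapidly decreasing functions is a $K$-theory isomorphism [Jol].

**(Q4)** An HHG has finite asymptotic dimension [BHS3]. Hence it and its subgroups act amenably on a compact space [HR], so their assembly maps are injective [Hig].

**(Q5)** For a countable group $\Gamma$ there are a separable $\Gamma$-$C^*$-algebra $B$ and a class $\nu\in KK^\Gamma(\mathbb C,B)$ with two properties.

1. For each $G\le\Gamma$, the image of $\mu_G$ is the kernel of $\nu_*\colon K_*(C^*_rG)\to K_*(B\rtimes_rG)$.
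2. For each second countable, locally compact, proper $\Gamma$-space $P$, the pullback of $\nu$ to $RKK^\Gamma(P;\mathbb C,B)$ is zero.

This is due to Meyer and Nest [MN, §§4, 5, 7, 10], with $B$ the cone of the Dirac morphism. Property 1 holds because the Dirac morphism induces the assembly map and restricts to a Dirac morphism for each subgroup. Property 2 holds because $B$ is weakly contractible.

### Barycentres

**Lemma 2.1.** *If $\Gamma$ acts metrically properly and coboundedly by isometries on an injective metric space $Y$, then $\Gamma$ has coarse barycentres.*

*Proof.* Let $\Delta(Y)$ be the set of $f\colon Y\to\mathbb R$ with $f(x)+f(x')\ge d_Y(x,x')$ for all $x,x'$. There is a map from $\Delta(Y)$ to the injective hull of $Y$ that is $1$-Lipschitz for the supremum distance and commutes with isometries [Lan, §3]. Here the injective hull is $Y$ itself.

Fix $x_0\in Y$. For $y\in Z$ put $f_y(x)=\sum_ay_a\,d_Y(ax_0,x)$. Then $f_y\in\Delta(Y)$, and $y\mapsto f_y$ is equivariant. The orbit map is Lipschitz, say with constant $\Lambda$, so $\sup|f_y-f_{y'}|\le\Lambda\|y-y'\|$. We obtain an equivariant Lipschitz map $Z\to Y$. Since $Y$ is geodesic, the orbit map is a quasi-isometry. Compose with a quasi-inverse. ∎

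**Lemma 2.2.** *Let $\Gamma$ have coarse barycentres with constant $C$. Give the Rips complex $P=\{z\in Z:\operatorname{diam}\operatorname{supp}z\le 8C\}$ the $\ell^1$ metric. Then there is an equivariant Lipschitz map $\beta\colon Z\to P$.*

*Proof.* Let $Z_1=\{y:|b(y)|\le C\}$. Its translates cover $Z$, since $y\in b(y)Z_1$. Put
$$f_g(y)=\max\{0,\,1-\operatorname{dist}(y,gZ_1)\}.$$
These functions are $1$-Lipschitz and $\sum_gf_g\ge1$. If $f_g(y)>0$, then $d_\Gamma(b(y),g)\le4C$, so boundedly many are nonzero at each point. Take $\beta(y)_g=f_g(y)/\sum_hf_h(y)$. ∎

### Convolution algebras

Let $G\le\Gamma$. On nonnegative functions, $\|\cdot\|_*$ is monotone, subadditive and submultiplicative. For a Banach space $X$, let $\mathcal A(G,X)$ be the completion of the finite sums $\sum\xi_gg$, with $\xi_g\in X$, for the norm $\big\|g\mapsto\|\xi_g\|\big\|_*$.

If $D$ is a $G$-$C^*$-algebra, then $\mathcal A(G,D)$ is a Banach algebra with product $(ag)(bh)=a\,g(b)\,gh$. It maps continuously to $D\rtimes_rG$. For $s>0$, the norm $\big\|g\mapsto e^{s|g|}\|a_g\|\big\|_*$ defines a Banach algebra $\mathcal A_s(G,D)\subset\mathcal A(G,D)$.

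## 3. Reduction to a theorem about cocycles

For finite $F\subset\Gamma$ let $Z_F$ be the simplex of probability measures on $F$. A map from $Z$ to a Banach space is *smooth* if it is smooth, up to the boundary, on every $Z_F$. Its differential at a point is then a linear map on $E$.

A $1$-form $\omega$ on $Z$ with values in a Banach space $X$ is *$L$-bounded* if each $\omega_y$ is a finite sum $\sum a_j\phi_j$, with $a_j\in X$ and $\phi_j\in E^*$, such that $\sum\|a_j\|\|\phi_j\|\le L$.

The following theorem is proved in §§4–6.

**Theorem C.** *Let $\Gamma$ be finitely generated, let $G\le\Gamma$, and let $D$ be a unital $G$-$C^*$-algebra. Let $u$ be a smooth map from $Z$ to the unitary group of $D$, and put $w_g=u(go)$. Suppose that*
$$u(o)=1,\qquad u(gy)=w_g\,g(u(y))\quad(g\in G,\ y\in Z),$$
*and that $\omega=u^{-1}du$ is $L$-bounded for some $L$.*

*Let $s>0$, and let $p=\sum p_gg\in\mathcal A_{2s}(G,D)$ be an idempotent whose coefficients commute with all values of $u$. Then $p^w=\sum p_gw_g\,g$ is an idempotent, and $[p]=[p^w]$ in $K_0(\mathcal A(G,D))$.*

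To apply it we need a suitable representative of the class $\nu$ of (Q5).

**Proposition 3.1.** *Let $\Gamma$ have coarse barycentres. There are countably generated $\Gamma$-Hilbert $B$-modules $\mathcal E^\pm$ and a smooth equivariant map $U$ from $Z$ to the unitaries $\mathcal E^+\to\mathcal E^-$ such that:*

1. *$U(y)-U(y')$ is compact for all $y,y'$;*
2. *the cycle $(\mathcal E^+,\mathcal E^-,U(o))$ represents $\nu$;*
3. *the $\mathcal K(\mathcal E^+)$-valued form $U^*dU$ is $L$-bounded for some $L$.*

*Proof.* **Step 1: a continuous family over $P$.** The complex $P$ of Lemma 2.2 is a proper cocompact $\Gamma$-space. Represent $\nu$ by an operator $F\colon\mathcal E^+\to\mathcal E^-$ that is unitary and invariant modulo compact operators. Put $\mathcal H=\ell^2(\Gamma\times\mathbb N)\otimes B$ and add the degenerate cycle $(\mathcal H,\mathcal H,1)$.

Choose $c\in C_c(P)$ with $c\ge0$ and $\sum_gc(g^{-1}z)=1$, and set
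$$F_z=\sum_gc(g^{-1}z)\,g(F).$$
This family is equivariant and norm-continuous, and $F_z-F$ is compact. It represents the pullback of $\nu$ to $P$.

By the equivariant stabilisation theorem for proper actions [EM, §3.1], both modules $C_0(P,\mathcal E^\pm)$ are equivariantly isomorphic to $C_0(P,\mathcal H)$. Let $\mathcal L$ be the algebra of invariant adjointable operators on the latter. Let $\mathcal J$ be the ideal of $T\in\mathcal L$ such that $fT$ is compact for all $f\in C_0(P)$.

The family $(F_z)$ gives a unitary in $\mathcal L/\mathcal J$. Its index in $K_0(\mathcal J)$ depends only on its class in $RKK^\Gamma(P;\mathbb C,B)$, as one sees by averaging and stabilising a homotopy in the same way. By (Q5) this index is zero.

An Eilenberg swindle gives $K_1(\mathcal L)=0$, so the unitary has class zero in $K_1(\mathcal L/\mathcal J)$. After adding an identity matrix it is therefore connected to $1$, and so lifts to a unitary over $\mathcal L$. Adding an identity matrix amounts to adding more copies of the degenerate cycle.

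We thus obtain an equivariant family of unitaries $U^0(z)\colon\mathcal E^+\to\mathcal E^-$ such that $z\mapsto U^0(z)-F_z$ is norm-continuous with compact values. By cocompactness, $U^0$ is uniformly continuous on $P$.

**Step 2: smoothing Lipschitz functions.** Every Lipschitz $f\colon Z\to\mathbb R$ is a uniform limit of smooth functions with the same Lipschitz constant. To see this, extend $f$ with the same constant to the completion of $o+E$, and put
$$\tilde f(y)=\mathbb E\,f\Big(y+\sum_{a\ne o}\xi_a(a-o)\Big).$$
Here the $\xi_a$ are independent real random variables with smooth compactly supported densities, and $\sum_a|a|\sup|\xi_a|$ is as small as we like. On each $Z_F$, the function $\tilde f$ is the restriction of a convolution with a smooth density, so it is smooth.

**Step 3: a smooth family over $Z$.** Choose $0<\delta\le1/4$ such that $\|z-z'\|_1\le4\delta$ implies $\|U^0(z)-U^0(z')\|\le1/2$. Choose $z_1,\dots,z_m\in P$ whose translates are $\delta$-dense.

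Approximate $y\mapsto\|\beta(y)-z_j\|_1$ within $\delta$ by Step 2, and compose with a smooth cutoff. This gives a smooth Lipschitz function $\psi_j\colon Z\to[0,1]$ that equals $1$ where $\|\beta(y)-z_j\|_1\le\delta$ and vanishes where $\|\beta(y)-z_j\|_1\ge4\delta$. Put
$$U^1(y)=\frac{\sum_{g,j}\psi_j(g^{-1}y)\,U^0(gz_j)}{\sum_{g,j}\psi_j(g^{-1}y)} .$$
The denominator is at least $1$. Near a given $y$, a pair $(g,j)$ contributes only if the supports of $gz_j$ and $\beta(y)$ meet. The number of such pairs is uniformly bounded.

So $U^1$ is smooth and equivariant, $U^1(y)-F$ is compact, and $\|U^1(y)-U^0(\beta(y))\|\le1/2$. The form $dU^1$ is a sum of boundedly many differentials of the functions $\psi_j(g^{-1}\cdot)$. Their coefficients are the compact operators $U^0(gz_j)-U^1(y)$, divided by the denominator.

Let $U=U^1\big((U^1)^*U^1\big)^{-1/2}$. On operators within $1/2$ of a unitary, taking the polar part is a smooth operation with uniformly bounded derivative, and this derivative preserves compactness. Also $U(y)-F$ is compact. The three assertions follow. ∎

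**Proof of Theorem B, assuming Theorem C.** Let $\mathcal K=\mathcal K(\mathcal E^+)$, with the conjugation action, and let $D$ be $\mathcal K$ with a unit adjoined. Put $u(y)=U(o)^*U(y)\in1+\mathcal K$. By Proposition 3.1, $u$ satisfies the hypotheses of Theorem C.

The unitaries $w_g$ form a cocycle. So $g\mapsto g$ and $g\mapsto w_gg$ define homomorphisms
$$i,\ i^w\colon C^*_rG\to D\rtimes_rG .$$
They agree modulo the ideal $\mathcal K\rtimes_rG$, whose extension splits. Hence $i_*-i^w_*$ takes values in the direct summand $K_*(\mathcal K\rtimes_rG)$ of $K_*(D\rtimes_rG)$.

If we identify $\mathcal E^-$ with $\mathcal E^+$ using $U(o)$, the operator of the cycle becomes $1$ and the action of $g$ on $\mathcal E^-$ becomes $w_gg$. This is the cocycle picture of [Tho]. By the definition of descent, $\nu_*$ is therefore $i_*-i^w_*$ followed by the map $K_*(\mathcal K\rtimes_rG)\to K_*(B\rtimes_rG)$ induced by $\mathcal E^+$. By (Q5), it suffices to prove $i_*x=i^w_*x$ for classes $x$ coming from $\mathcal A(G)$.

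First, every such class comes from some $\mathcal A_{2s}(G)$. Approximate an idempotent matrix over $\mathcal A(G)$ by a finitely supported $a$ with $\|a^2-a\|<1/4$. Since $a$ is finitely supported, the same inequality holds in $\mathcal A_{2s}$ for small $s$. Holomorphic functional calculus gives an idempotent there, which has the original class if the approximation is close enough. For an invertible matrix, approximate both it and its inverse and argue in the same way.

For $K_0$, apply Theorem C to the algebra $M_n\otimes D$ and the map $1\otimes u$, and pass to the reduced crossed product. This gives $i_*[p]=i^w_*[p]$ for every idempotent $p\in M_n(\mathcal A_{2s}(G))$.

For $K_1$, use the natural injection $K_1(A)\to K_0(C(S^1)\otimes A)$. It sends an invertible $n\times n$ matrix $v$ to $[p]-[1_n]$, where $p$ is the standard loop of idempotents. The entries of $p$ are polynomials in $v$ and $v^{-1}$ with coefficients in $C(S^1)$. So if $v$ is invertible over $\mathcal A_{2s}(G)$, then $p\in\mathcal A_{2s}(G,M_{2n}(C(S^1)))$. Theorem C for $M_{2n}(C(S^1))\otimes D$ gives $i_*[v]=i^w_*[v]$. This proves the first assertion.

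If $\Gamma$ has rapid decay, so does $G$ for the restricted length. Then $H^\infty(G)\subset\mathcal A(G)$, and $K_*(\mathcal A(G))\to K_*(C^*_rG)$ is onto by (Q3). ∎

**Proof of Theorem A.** Surjectivity follows from (Q1), Lemma 2.1, (Q2) and Theorem B. Injectivity is (Q4). ∎

## 4. Differential forms on $Z$

For the rest of the paper we fix the data of Theorem C, with $L\ge1$.

### A pointwise norm

A *frame* is a tuple $(v_1,\dots,v_k)$ in $E$ with $\|\sum c_iv_i\|\le(\sum c_i^2)^{1/2}$ for all real $c_i$. For an alternating real $k$-linear map $\alpha\colon E^k\to D$, let $|\alpha|\in[0,\infty]$ be the supremum of $\|\alpha(v_1,\dots,v_k)\|$ over all frames. Write $\iota_v$ for contraction with $v$.

**Lemma 4.1.** *Let $\alpha$ have degree $k$.*

(a) *$|\iota_v\alpha|\le2\sqrt k\,\|v\|\,|\alpha|$ for $v\in E$.*

(b) *$|a\phi\wedge\alpha|\le\|a\|\,\|\phi\|\,|\alpha|$ for $a\in D$ and $\phi\in E^*$.*

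(c) *$|A^*\alpha|\le\|A\|^k|\alpha|$ for a bounded linear map $A\colon E\to E$.*

*Proof.* (a) We may assume $\|v\|=1$ and $k\ge2$. If $(v_1,\dots,v_{k-1})$ is a frame, then by Cauchy–Schwarz so is
$$\big(k^{-1/2}v,\ (1-\tfrac1k)^{1/2}v_1,\ \dots,\ (1-\tfrac1k)^{1/2}v_{k-1}\big).$$
Now use $(1-1/k)^{-(k-1)/2}\le\sqrt e<2$.

(b) An orthogonal change of a frame $(v_0,\dots,v_k)$ gives another frame, and changes the value of $\phi\wedge\alpha$ by at most a sign. So we may assume $\phi(v_i)=0$ for $i\ge1$. Only the term $\phi(v_0)\alpha(v_1,\dots,v_k)$ then remains.

(c) A linear contraction sends frames to frames. ∎

### The weighted norm

A *$k$-form* assigns to each $y\in Z$ an alternating $k$-linear map $\alpha_y\colon E^k\to D$, so that the restriction to each $Z_F$ is a smooth differential form. A *form* is a sequence consisting of one $k$-form for each $k\ge0$. The exterior derivative $d$ and the usual calculus are defined simplex by simplex. All commutators $[\,\cdot,\cdot\,]$ are graded. We write $\omega$ also for left exterior multiplication by $\omega$, and similarly for other forms.

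Put
$$r(y)=\Big(\sum_ay_a|a|^2\Big)^{1/2},\qquad V(y)=o-y,\qquad \iota=\iota_V .$$
Then $r^2$ is affine, $\|V\|\le r$, and $|r(gy)-r(y)|\le|g|$.

Let $\kappa\in(0,1]$ be a parameter, to be chosen in §6. For a $k$-form $\alpha$ define
$$\langle\alpha\rangle_y=e^{-sr(y)}|\alpha_y|,\qquad m_k(y)=\kappa r(y)+\sqrt k,$$
$$\|\alpha\|=\sup_{y\in Z}\max\Big\{\langle\alpha\rangle_y,\ \frac{\langle\iota\alpha\rangle_y}{m_k(y)}\Big\}.$$
The second entry is omitted when $k=0$. For a general form take the supremum over degrees. By Lemma 4.1(a), a $k$-form satisfies
$$\|\alpha\|\le\sup_y\,(1+2r(y))\,\langle\alpha\rangle_y.\tag{4.1}$$

Operator norms refer to $\|\cdot\|$ unless stated otherwise. An operator $T$ on forms is *tame* if both $T$ and $[d,T]$ are bounded. Sums and products of tame operators are tame.

The algebra $D$ acts on forms on both sides. The group $G$ acts by
$$(g\alpha)_y(v_1,\dots,v_k)=g\big(\alpha_{g^{-1}y}(g^{-1}v_1,\dots,g^{-1}v_k)\big),$$
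and this action commutes with $d$. The hypothesis on $u$ says that $g\cdot u=w_g^{-1}u$. Hence $\omega$ is $G$-invariant.

**Lemma 4.2.** *We have $\|g\|\le(1+3|g|)e^{s|g|}$ and $\|\omega\|\le2L/\kappa$. Left multiplication by $\omega$, by $u$ and by $u^{-1}$ is tame.*

*Proof.* Clearly $\langle g\alpha\rangle_y\le e^{s|g|}\langle\alpha\rangle_{g^{-1}y}$. Moreover
$$\iota\,g=g\,(\iota+\iota_v),\qquad\text{where } v=g^{-1}o-o\text{ and }\|v\|=|g|.\tag{4.2}$$
For $\alpha$ of degree $k\ge1$, Lemma 4.1(a) gives
$$\langle\iota g\alpha\rangle_y\le e^{s|g|}\big(m_k(y)+\kappa|g|+2\sqrt k\,|g|\big)\|\alpha\|\le e^{s|g|}(1+3|g|)\,m_k(y)\,\|\alpha\| .$$

By Lemma 4.1(b), $\langle\omega\alpha\rangle_y\le L\langle\alpha\rangle_y$. Since $\iota\omega\alpha=\omega(V)\alpha-\omega\iota\alpha$, we also have
$$\langle\iota\omega\alpha\rangle_y\le L\,(r+m_k)\|\alpha\|\le(2L/\kappa)\,m_{k+1}\|\alpha\| .$$

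Multiplication by $u$ is an isometry. Tameness now follows from $[d,\omega]=-\omega^2$, $[d,u]=u\omega$ and $[d,u^{-1}]=-\omega u^{-1}$. ∎

Let $\Omega$ be the completion, for the *graph norm* $\|\alpha\|+\|d\alpha\|$, of the space of forms on which this norm is finite. It is a Banach right $D$-module, graded by parity. The operator $d$ and all tame operators are bounded on $\Omega$.

A bounded map between Banach right modules over a unital Banach algebra $R$ is *finite* if it factors through some $R^n$ by bounded module maps. It is *compact* if it is a norm limit of finite maps.

## 5. A parametrix for the curved connections

For $t\in[0,1]$ put
$$\nabla=\nabla_t=d+t\omega,\qquad \Theta=\Theta_t=\nabla_t^2=(t^2-t)\,\omega^2 .$$
Then $\|\Theta\|\le L^2/\kappa^2$. All estimates in this section are uniform in $t$.

### Radial parallel transport

The flow of $V$ is $\varphi_\sigma(y)=o+e^{-\sigma}(y-o)$, for $\sigma\ge0$. Define $q_\sigma\colon Z\to D$ by
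$$q_0=1,\qquad \partial_\sigma q_\sigma=q_\sigma\cdot\varphi_\sigma^*\big(t\,\omega(V)\big).$$
It is smooth, and it is unitary because $\omega$ is skew-adjoint. The operators $T_\sigma\alpha=q_\sigma\,\varphi_\sigma^*\alpha$ form a semigroup and commute with $\iota$. By Cartan's formula,
$$\partial_\sigma T_\sigma=T_\sigma[\nabla,\iota]=[\nabla,\iota]\,T_\sigma .\tag{5.1}$$

We have $[\nabla,[\nabla,\iota]]=\Theta\iota-\iota\Theta=-\Theta(V,\cdot)$. Differentiating $T_{\sigma-\sigma'}\nabla T_{\sigma'}$ in $\sigma'$ therefore gives
$$[\nabla,T_\sigma]=-\int_0^\sigma T_{\sigma-\sigma'}\,\Theta(V,\cdot)\,T_{\sigma'}\,d\sigma' .\tag{5.2}$$

**Lemma 5.1.** *Put $a_k(y)=k+sr(y)/3$. For a $k$-form $\alpha$ and $0\le\sigma\le1$,*
$$\langle T_\sigma\alpha\rangle_y\le e^{-\sigma a_k(y)}\langle\alpha\rangle_{\varphi_\sigma y},\qquad
\langle[\nabla,T_\sigma]\alpha\rangle_y\le\sigma L^2r(y)\,e^{-\sigma a_k(y)}\langle\alpha\rangle_{\varphi_\sigma y}.$$

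*Proof.* Lemma 4.1(c) gives $|(T_\sigma\alpha)_y|\le e^{-k\sigma}|\alpha_{\varphi_\sigma y}|$. Also $r(\varphi_\sigma y)=e^{-\sigma/2}r(y)\le(1-\sigma/3)r(y)$. This proves the first inequality.

Next, $\Theta(V,\cdot)=(t^2-t)\big(\omega(V)\omega-\omega\,\omega(V)\big)$. By Lemma 4.1(b), multiplication by this form has pointwise norm at most $L^2r$. Since $r$ decreases along the flow, (5.2) gives the second inequality. ∎

Fix a second parameter $\tau\in(0,1]$. Call an operator $W$ *$c$-tempered* if
$$\langle W\alpha\rangle_y\le c\,(1+k+r(y))^3\,\|\alpha\|$$
whenever $W\alpha$ has degree $k$. By Lemma 4.2 and its proof, $\omega W$ and $W\omega$ are then $(2Lc/\kappa)$-tempered.

**Lemma 5.2.** *If $W$ is $c$-tempered, then $T_\tau W$ and $[\nabla,T_\tau]W$ have norm at most $C(s,L,\tau)\,c$. In particular $T_\tau$ is tame.*

*Proof.* Combine (4.1) with Lemma 5.1: the factor $e^{-\tau(k+sr/3)}$ dominates every polynomial in $k$ and $r$. For tameness take $W=1$ and use $[d,T_\tau]=[\nabla,T_\tau]-t[\omega,T_\tau]$. ∎

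Now define
$$H_t=\int_0^\tau T_\sigma\,\iota\,d\sigma,\qquad N_t=\int_0^\tau[\nabla,T_\sigma]\,\iota\,d\sigma,\qquad \eta=\frac{3\kappa}{s}+2\sqrt\tau .$$
By (5.1),
$$[\nabla_t,H_t]=T_\tau-1+N_t.\tag{5.3}$$

The next lemma is the central estimate. Its last inequality has an extra factor $\sqrt\tau$, which can be made small after $\kappa$ has been fixed.

**Lemma 5.3.** *For all $t,t'\in[0,1]$ and $g\in G$,*
$$\|H_t\|\le\eta,\qquad \|N_t\|\le\frac{3L^2}{s}\,\eta,\qquad \|H_t\,g\,H_{t'}\|\le4\eta\sqrt\tau\,|g|\,e^{s|g|}.$$

*Proof.* Since $\iota^2=0$, we have $\iota H_t=0$. The operator $\iota$ anticommutes with $\Theta(V,\cdot)$ because $\Theta(V,V)=0$. So (5.2) gives $\iota N_t=0$ as well. In all three cases we therefore need only bound $\langle\cdot\rangle_y$.

Fix $y$ and $k$, and let $J=\int_0^\tau e^{-\sigma a_k(y)}d\sigma$. Then $J\le\min\{\tau,1/a_k(y)\}$, and in particular $J\le\sqrt{\tau/k}$ for $k\ge1$. Hence
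$$r(y)J\le3/s,\qquad\sqrt{k+1}\,J\le2\sqrt\tau,\qquad m_{k+1}(y)J\le\eta .$$
Also $\int_0^\tau\sigma e^{-\sigma a_k(y)}d\sigma\le J^2$, since the left side is the integral of $e^{-(\sigma_1+\sigma_2)a_k(y)}$ over the triangle $\sigma_1+\sigma_2\le\tau$ in $[0,\tau]^2$.

Let $\alpha$ have degree $k+1$. Then $\langle\iota\alpha\rangle_{\varphi_\sigma y}\le m_{k+1}(y)\|\alpha\|$, and Lemma 5.1 gives
$$\langle H_t\alpha\rangle_y\le J\,m_{k+1}(y)\|\alpha\|,\qquad\langle N_t\alpha\rangle_y\le L^2r(y)J^2m_{k+1}(y)\|\alpha\|.$$
This proves the first two bounds.

Let $\alpha$ have degree $k+2$. Since $\iota H_{t'}=0$, formula (4.2) gives $\iota gH_{t'}\alpha=g\,\iota_vH_{t'}\alpha$. By Lemma 4.1(a), at every point
$$\langle\iota gH_{t'}\alpha\rangle\le2\sqrt{k+1}\,|g|\,e^{s|g|}\,\eta\,\|\alpha\|.$$
Applying $\int_0^\tau T_\sigma\,d\sigma$ and evaluating at $y$ multiplies this bound by at most $J$. This proves the third bound. ∎

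### A compact operator homotopic to the identity

**Lemma 5.4.** *For each $\delta\in(0,1)$ there are right $D$-linear operators $S$ and $I$ on forms, of degrees $0$ and $-1$, with $[d,I]=S-1$ and the following properties: $S$ is $e^s$-tempered, $I$ is $2e^s\delta$-tempered, and $S$ is compact on $\Omega$.*

*Proof.* Choose a smooth compactly supported $\chi\colon[0,\infty)\to[0,1-\delta]$ with $\chi=1-\delta$ on $[0,1/\delta]$ and $|\chi'(x)|\le\delta/x$. This is possible because $\int^\infty dx/x$ diverges. Define an affine map $\pi\colon Z\to Z$ by
$$\pi(a)=o+\chi(|a|)(a-o)\qquad(a\in\Gamma).$$
If $|a|\le|a'|$, then
$$\pi(a')-\pi(a)=\chi(|a'|)(a'-a)+\big(\chi(|a'|)-\chi(|a|)\big)(a-o).$$
This has norm at most $(1-\delta)d_\Gamma(a,a')+\delta\,d_\Gamma(a,a')$. By the definition of the Kantorovich norm, the linear part of $\pi$ is a contraction. Moreover $r(\pi y)\le r(y)$, and
$$\|\pi y-y\|\le\sum_ay_a\big(1-\chi(|a|)\big)|a|\le\delta\big(r(y)+r(y)^2\big).$$

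The image of $\pi$ lies in a simplex $\Sigma=Z_F$ with $o\in F$. Choose $\rho\in(0,1)$ with $\rho(\operatorname{diam}F)^2\le\delta$. For $z\in\Sigma$ put
$$\Phi_z(y)=(1-\rho)\pi(y)+\rho z .$$
The linear part $A$ of $\Phi_z$ is a contraction, and
$$\|\Phi_zy-y\|\le\delta(1+r(y))^2,\qquad r(\Phi_zy)^2\le r(y)^2+1 .$$

Let $z$ be random, with a smooth density compactly supported in the interior of $\Sigma$. Put $S=\mathbb E\,\Phi_z^*$. Let $I$ be the average of the straight-line homotopy operators:
$$(I\alpha)_y(v_1,\dots,v_k)=\mathbb E\int_0^1\alpha_{(1-\lambda)y+\lambda\Phi_zy}\big(\Phi_zy-y,\ A_\lambda v_1,\dots,A_\lambda v_k\big)\,d\lambda,$$
where $A_\lambda=1-\lambda+\lambda A$. Then $[d,I]=S-1$. Along these segments $r\le r(y)+1$, because $r^2$ is affine. The tempered bounds follow from Lemma 4.1(a) and (c).

Finally, $S$ is the composite of three maps:

* restriction from $\Omega$ to continuous forms on $\Sigma$;
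* an integral operator on $\Sigma$ with a smooth scalar kernel in each degree, obtained by the substitution $z'=(1-\rho)x+\rho z$;
* the pullback $\pi^*$.

The first map is bounded. By (4.1), the third is bounded from the $C^1$ norm to the graph norm. Only degrees at most $\dim\Sigma$ occur. Approximating the kernels in $C^1(\Sigma\times\Sigma)$ by polynomials therefore approximates $S$ on $\Omega$ by finite operators. ∎

**Proposition 5.5.** *Given $\kappa,\tau\in(0,1]$ and $\varepsilon>0$, there are tame right $D$-linear operators $Q_t$, $Y_t$, $\Xi_t$ for $t\in[0,1]$, of degrees $-1,0,0$, such that $\Xi_t$ is compact on $\Omega$ and*
$$[\nabla_t,Q_t]=1+Y_t-\Xi_t,\qquad\|Y_t\|\le\frac{3L^2}{s}\,\eta+\varepsilon,\qquad\|Q_t+H_t\|\le\varepsilon .$$

*Proof.* Put $Q_t=-H_t-T_\tau I$ and $\Xi_t=T_\tau S$. We have
$$[\nabla,T_\tau I]=[\nabla,T_\tau]I+T_\tau(S-1)+t\,T_\tau[\omega,I].$$
Together with (5.3), this gives the required identity with
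$$Y_t=-N_t-[\nabla,T_\tau]I-t\,T_\tau[\omega,I].$$
By Lemma 5.2, the last two terms and $T_\tau I$ have norm $O(\delta)$ for fixed $\kappa,\tau$. Taking $\delta$ small and using Lemma 5.3 gives the estimates.

The operator $\Xi_t$ is compact because $S$ is compact and $T_\tau$ is tame. It is bounded by Lemma 5.2. Since $[d,S]=0$,
$$[d,\Xi_t]=[\nabla,T_\tau]S-t\,\omega T_\tau S+t\,T_\tau\omega S,$$
which is bounded by the same lemma. So $\Xi_t$ is tame.

Next, $[d,Q_t]=1+Y_t-\Xi_t-t[\omega,Q_t]$ is bounded, so $Q_t$ is tame. The operator $[d,Q_t]$ commutes with $d$, so it is tame too. The same identity now shows that $Y_t$ is tame. ∎

We also need the Poincaré lemma in this norm.

**Lemma 5.6.** *Let $\Pi_0\alpha$ be the constant function whose value is that of the degree-zero part of $\alpha$ at $o$. There is a tame right $D$-linear operator $H_\infty$ of degree $-1$ with $[d,H_\infty]=\Pi_0-1$.*

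*Proof.* Take the usual radial homotopy operator $H_\infty=\int_0^\infty\varphi_\sigma^*\,\iota\,d\sigma$, that is,
$$(H_\infty\alpha)_y(v_1,\dots,v_k)=\int_0^1\lambda^k\,\alpha_{o+\lambda(y-o)}(V(y),v_1,\dots,v_k)\,d\lambda .$$
It satisfies the identity, and it is $2$-tempered by Lemma 4.1(a). With $t=0$ we have $H_\infty=H_0+T_\tau H_\infty$. So $H_\infty$ is bounded by Lemmas 5.2 and 5.3. It is tame because $\Pi_0$ is bounded. ∎

## 6. The index and the proof of Theorem C

### Fredholm operators over a Banach algebra

Let $R$ be a unital Banach algebra. A bounded map $T\colon M\to M'$ of Banach right $R$-modules is *Fredholm* if it is invertible modulo compact maps. By a Neumann series, it is then invertible modulo finite maps. Being Fredholm is an open condition. We recall the standard construction of the index.

**Lemma 6.1.** *A Fredholm operator has an index in $K_0(R)$, which is locally constant in the operator norm. Suppose that $M\cong fR\oplus M_1$ for an idempotent $f\in R$, that $T$ vanishes on $fR$, and that $T\colon M_1\to M'$ is an isomorphism. Then $\operatorname{ind}T=[f]$.*

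*Proof.* Call $b\colon M\to R^n$ *adapted* if $(T,b)\colon M\to M'\oplus R^n$ has a bounded left inverse $\ell$. Adapted maps exist: if $T'T=1-ab$, with $ab$ factoring through $R^n$, then $b$ is adapted.

The map $(T,b)$ is invertible modulo finite maps, so the idempotent $1-(T,b)\ell$ is finite. Its image is then a retract of some $R^m$. Thus the cokernel $C_b$ of $(T,b)$ is finitely generated and projective. Put $\operatorname{ind}T=[R^n]-[C_b]$.

Any $b'\colon M\to R^{n'}$ factors through $(T,b)$, so $C_{(b,b')}\cong C_b\oplus R^{n'}$. Hence the index does not depend on $b$.

If $\tilde T$ is close to $T$, then
$$(\tilde T,b)=\big(1+(\tilde T-T,0)\,\ell\big)(T,b),$$
and the first factor is invertible. So $b$ is adapted for $\tilde T$, and the two cokernels are isomorphic.

For the last assertion, take for $b$ the projection to $fR\subset R$. Then $C_b\cong(1-f)R$. ∎

### The module

Put $R=\mathcal A(G,D)$ and $\mathcal M=\mathcal A(G,\Omega)$. Then $\mathcal M$ is a Banach right $R$-module, with $(\xi g)(ah)=\xi\,g(a)\,gh$. For $\xi=\sum\xi_gg$ write
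$$\|\xi\|=\big\|g\mapsto\|\xi_g\|\big\|_* .$$
The complete norm of $\mathcal M$ is equivalent to $\|\xi\|+\|d\xi\|$. As before, operator norms and tameness refer to $\|\cdot\|$.

Right $D$-linear operators on $\Omega$ act on $\mathcal M$ coefficient by coefficient. The resulting operators are $R$-linear and obey the same bounds. Compact operators give compact operators.

By Lemma 4.2, the algebra $\mathcal A_{2s}(G,D)$ acts on $\mathcal M$ on the left, by $(ag)(\xi h)=a\,g(\xi)\,gh$. This action is $R$-linear and commutes with $d$. In particular,
$$\|p\|\le C_0:=\big\|g\mapsto(1+3|g|)\,e^{s|g|}\,\|p_g\|\big\|_*<\infty .$$
The constant $C_0$ does not depend on $\kappa$, $\tau$ or $\varepsilon$.

The form $\omega$ is $G$-invariant and commutes with each $p_g$. So $p$ commutes with every $\nabla_t$, and $\nabla_t$ acts on
$$M=p\mathcal M=M^{\mathrm{ev}}\oplus M^{\mathrm{odd}}.$$
For an operator $T$ on $\mathcal M$ write $\hat T=pT|_M$. Then $\|\hat T\|\le C_0\|T\|$. Each $p_g$ commutes with $q_\sigma$, hence with $H_t$. Thus $H_t\,p\,H_{t'}=\sum_gp_g\,H_t\,g\,H_{t'}$, and Lemma 5.3 gives
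$$\|\hat H_t\hat H_{t'}\|\le4C_0^2\,\eta\sqrt\tau .\tag{6.1}$$

**Lemma 6.2.** *Let $A$ be a bounded odd $R$-linear operator on the Banach module $M$. Suppose that $A^2=\lambda(1+Y)$ modulo compact operators, where $\lambda>0$ and $Y$ is even, $R$-linear and tame with $\|Y\|<1$. Then $A\colon M^{\mathrm{ev}}\to M^{\mathrm{odd}}$ is Fredholm.*

*Proof.* For $c>0$, the expression $\|\xi\|+c\|d\xi\|$ is an equivalent complete norm on $M$. For this norm $Y$ has operator norm at most $\|Y\|+c\|[d,Y]\|$, which is less than $1$ for small $c$. So $1+Y$ is invertible. Then $A^2$, and hence $A$, is invertible modulo compact operators. ∎

We write $\operatorname{ind}A\in K_0(R)$ for the index of $A\colon M^{\mathrm{ev}}\to M^{\mathrm{odd}}$.

### Choice of constants

Make the following choices in order.

1. Choose $\kappa$ and $\tau_0$ so that $3C_0L^2\eta/s\le1/10$ whenever $\tau\le\tau_0$.
2. Put $\theta=10L^2/\kappa^2$. Then $\|\Theta_t\|/\theta\le1/10$.
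3. Choose $\tau\le\tau_0$ so that $4\theta C_0^2\eta\sqrt\tau\le1/10$.
4. Choose $\varepsilon$ in Proposition 5.5 so small that, for all $t,t'$,
$$\|\hat Y_t\|\le\tfrac15,\qquad\theta\,\|\hat Q_t\hat Q_{t'}\|\le\tfrac15 .\tag{6.2}$$

The last choice is possible by the first and third choices and (6.1). Define
$$A_t=\nabla_t+\theta\hat Q_t\quad\text{on }M.$$

**Lemma 6.3.** *Each $A_t$ is Fredholm, and $\operatorname{ind}A_0=\operatorname{ind}A_1$.*

*Proof.* Choose $\zeta>0$ with $\zeta\,\|[\omega,\hat Q_t]\|\le1/10$ for all $t$. Let $|t'-t''|\le\zeta$. An operator on the line segment from $A_{t'}$ to $A_{t''}$ has the form $A=\nabla_t+\theta Q$. Here $t$ lies between $t'$ and $t''$, and $Q$ is a convex combination of $\hat Q_{t'}$ and $\hat Q_{t''}$. We have
$$\theta^{-1}A^2=\theta^{-1}\Theta_t+[\nabla_t,Q]+\theta Q^2 .$$
Moreover
$$[\nabla_t,\hat Q_{t'}]=1+\hat Y_{t'}+(t-t')[\omega,\hat Q_{t'}]-\hat\Xi_{t'},$$
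and similarly for $t''$. By (6.2), modulo compact operators $\theta^{-1}A^2=1+Y$, where $Y$ is tame and
$$\|Y\|\le\tfrac1{10}+\tfrac15+\tfrac1{10}+\tfrac15<1 .$$
By Lemma 6.2 the whole segment consists of Fredholm operators, so $\operatorname{ind}A_{t'}=\operatorname{ind}A_{t''}$. Subdividing $[0,1]$ finishes the proof. ∎

### The endpoints

**Lemma 6.4.** *The element $p^w$ is an idempotent, $\operatorname{ind}A_0=[p]$, and $\operatorname{ind}A_1=[p^w]$.*

*Proof.* Let $t\in\{0,1\}$. Put $u_0=1$, $u_1=u$, $f_0=p$ and $f_1=p^w$. Then $\nabla=u_t^{-1}\circ d\circ u_t$, so $\nabla^2=0$.

Define $j\colon R\to\mathcal M$ by $j(\sum a_gg)=\sum(u_t^{-1}a_g)\,g$. Let $\operatorname{ev}\colon\mathcal M\to R$ evaluate the degree-zero part at $o$. Both maps are bounded and $R$-linear, and $\operatorname{ev}\circ j=1$.

Since $g\cdot u^{-1}=u^{-1}w_g$ and each $p_g$ commutes with $u$, we have
$$p\,j(a)=j(f_ta)\qquad(a\in R).$$
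As $j$ is injective, $f_t$ is an idempotent. It follows that
$$\Pi=p\,j\operatorname{ev}|_M=j\,f_t\operatorname{ev}|_M$$
is a finite idempotent on $M$, with image isomorphic to $f_tR$ and contained in degree zero. Also $\nabla\Pi=\Pi\nabla=0$.

By Lemma 5.6, $[\nabla,u_t^{-1}H_\infty u_t]=j\operatorname{ev}-1$ on $\mathcal M$. So the tame odd operator
$$h=-(1-\Pi)\,p\,u_t^{-1}H_\infty u_t\,(1-\Pi)$$
on $M$ satisfies $[\nabla,h]=1-\Pi$.

We deform $A_t$ in two stages. First, for $0<\lambda\le\theta$,
$$\lambda^{-1}(\nabla+\lambda\hat Q_t)^2=1+\hat Y_t+\lambda\hat Q_t^2-\hat\Xi_t .$$
By (6.2) and Lemma 6.2, we may therefore decrease $\theta$ to any $\lambda>0$ through Fredholm operators.

Second, let $Q=(1-c)\hat Q_t+ch$ with $c\in[0,1]$. Modulo compact operators,
$$\lambda^{-1}(\nabla+\lambda Q)^2=1+(1-c)\hat Y_t+\lambda Q^2 .$$
For small $\lambda$, Lemma 6.2 applies for every $c$. Hence $\operatorname{ind}A_t=\operatorname{ind}(\nabla+\lambda h)$.

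The operator $\nabla+\lambda h$ vanishes on the image of $\Pi$ and preserves $\ker\Pi$. On $\ker\Pi$ its square is $\lambda(1+\lambda h^2)$, which is invertible for small $\lambda$. By Lemma 6.1 its index is $[f_t]$. ∎

Lemmas 6.3 and 6.4 give $[p]=[p^w]$ in $K_0(\mathcal A(G,D))$. This proves Theorem C, and with it Theorems B and A. ∎
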